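# Quadratic word equations are in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of word equations is quadratic if every variable occurs in it at most twice. We prove that every solvable quadratic system has a solution of singly exponential length and a Nielsen derivation of polynomial length. Satisfiability of quadratic word equations is therefore NP-complete. This answers a question open since the work of Robson and Diekert in 1999.

## 1. Introduction

String solvers treat word equations by splitting variables. The chain-free fragment of Abdulla, Atig, Diep, Holík and Janků [1] makes splitting terminate by forbidding cyclic dependencies between variables. With length constraints some restriction is necessary, since Gambhir [6] has shown that word equations with length constraints are undecidable.

Word equations alone are decidable [11] and lie in PSPACE [13], even in nondeterministic linear space [7]. Plandowski and Rytter [14] conjectured that they are NP-complete. The basic test case is that of **quadratic** systems, in which each variable occurs at most twice. These allow cyclic dependencies, but splitting never increases their size [12].

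**Previous results.** Robson and Diekert [16] proved that a single quadratic equation is NP-hard. The splitting procedure gives nondeterministic linear space and a doubly exponential bound on the shortest solution. Membership in NP was known only for subclasses:

- variable-sparse and $k$-ordered equations (Day, Manea and Nowotka [3]);
- regular equations, where no variable is repeated within a side (Day and Manea [2]);
- equations with repetitions in only one side, and some further occurrence patterns (Yonemoto [17]).

Over free groups the quadratic problem is NP-complete [8]. The free monoid case is recorded as open in [4] and [17]. We settle it.

The *size* of a system is its number of occurrences of variables and constants. Variables may take the empty word as value.

**Theorem 1.** Every solvable quadratic system of size $n$

1. has a solution of length at most $2^{n^{O(1)}}$, and
2. can be reduced to the empty system by $n^{O(1)}$ Nielsen steps (the wins, ties and erasures of Section 2).

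Hence satisfiability of quadratic systems of word equations is NP-complete.

The conjecture for unrestricted word equations is not settled here. Our upper bound uses two published results.

**Theorem A** (Day and Manea [2]). Suppose a quadratic equation $P'$ is obtained from $P$ by Nielsen steps $x\mapsto yx$ in which $x$ occurs once on each side. Then $O(|P|^{12})$ such steps suffice.

They prove this for regular equations. The form above follows by treating all other variables as constants; see [17].

**Theorem B** (Kotzig [10]). If a nonempty finite graph has exactly one perfect matching, then some edge of that matching is a bridge.

**Outline.** Let $h$ be the logarithm of the length of a shortest solution. Along a suitable derivation, $h$ decreases by at most $1$ per step. We show that at each step one of two things holds. Either $h$ is polynomially bounded in terms of a simpler system, or it is polynomially close to one of polynomially many fixed numbers. This bounds the initial value of $h$.

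Sections 3 and 4 produce the fixed numbers from conjugacy equations. Sections 5–7 convert an arbitrary system to that form. Section 6 uses the first-return viewpoint of Rauzy induction [15], and Section 4 follows the spirit of the degeneration arguments of Kontsevich and Zorich [9].

## 2. Steps and rank

An equation has two nonempty *rows*. An occurrence of a symbol is a *token*, and the first token of a row is its *head*. If $a$ is a token of a variable that occurs twice, $\bar a$ is the other token.

A variable occurring twice in an equation is *internal* to it. It is *shared* if it occurs in both rows, and *doubled* otherwise. All other tokens of the equation are *inert*.

For a solution $\sigma$ put $\|\sigma\|=1+\sum_x|\sigma(x)|$. For a solvable system put
$$h(\mathcal E)=\log_2\min_\sigma\|\sigma\|.$$
When a solution is fixed, we also write a word for its value.

We use the following steps. Substitutions act on the whole system.

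- **Win.** If the heads of an equation are a variable $x$ and a symbol $y\ne x$, substitute $x\mapsto yx$ and cancel the leading $y$. We say that $x$ *wins over* $y$. This moves the token $y$ to just before $\bar x$, or deletes it if $x$ occurs only once. To win over a word is to win over its tokens in turn. A *right win* is the mirror image at the other end.
- **Tie.** Make the heads equal, substituting one for the other if necessary, and cancel them. A tie in a two-token equation discards that equation and is called a *removal*.
- **Erasure.** Substitute the empty word for some variables, and discard equations that become empty.
- **Cut.** In $U_1wU_2=V_1V_2$, substitute $w\mapsto w'w''$ and replace the equation by $U_1w'=V_1$ and $w''U_2=V_2$.

Steps preserve quadraticity. A solution of the new system *lifts* to the old one, and lifting at most doubles $\|\sigma\|$. Conversely, a solution without empty values *dictates* a step at any equation: the longer head wins, and heads of equal length tie. The new system inherits a solution that is no larger.

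The *weight* of a system is its size minus twice its number of equations. A system is *proper* if each equation has at least three tokens. Removals make any solvable system proper.

Call a step *neutral* if it is a removal, or a win, right win or cut whose substituted variable occurs twice. Neutral steps preserve weight. In a proper system all other steps lower it, and so does splitting an equation at a token boundary in both rows.

The *rank* of a proper system is the triple
$$(\text{weight},\ \text{number of equations},\ \text{size of the first equation}),$$
ordered lexicographically. A proper system of weight at most $n$ has size at most $3n$, so there are $O(n^3)$ such ranks. The empty system has the least rank and $h=0$.

Fix $n$ and a rank $R$ of positive weight at most $n$. Let $M$ bound $h$ on all solvable proper systems of smaller rank. We write "poly" for a polynomial in $n$ that does not depend on $R$, $M$ or the system.

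Call a solvable system **low** if $h\le M+\mathrm{poly}$. In particular, a system is low if polynomially many steps lead from it to a solvable proper system of rank less than $R$. For solvable systems, write $\mathcal E\approx\mathcal F$ if $|h(\mathcal E)-h(\mathcal F)|\le\mathrm{poly}$.

**Proposition 2.** Every solvable proper system of rank $R$ is low.

Part 1 of Theorem 1 follows by induction over the ranks.

## 3. The hexagon identity

We also allow *conjugacies* $\alpha\sim\beta$, which require the values of $\alpha$ and $\beta$ to be conjugate. The cyclic words $\alpha$ and $\beta$ are the *faces*.

A *cylinder* is an equation $t\alpha=\beta t$, where $t$ is a variable. It is solvable in $t$ exactly when $\alpha\sim\beta$, and then $t$ can be chosen no longer than $\alpha$. Wins and right wins of $t$ rotate the faces.

A variable occurring twice in the faces has one of three *types*: shared by the faces, doubled in $\alpha$, or doubled in $\beta$. A *hexagon* is a set of three variables, one of each type. A conjugacy or cylinder is **mixed** if it has a hexagon.

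A hexagon $\{r,x,y\}$ cuts the faces into six blocks, which we number as follows:
$$
\underbrace{rA_1}_{0}\ \underbrace{xA_2}_{1}\ \underbrace{xA_3}_{2}
\ \sim\
\underbrace{rB_1}_{5}\ \underbrace{yB_2}_{4}\ \underbrace{yB_3}_{3}.
$$
Write this as a cylinder. Let $r$ win over $tB_2$, then $y$ over $rA_1$, and then $x$ over $yB_3$:
$$
\begin{aligned}
rA_1xA_2xA_3t&=tB_2yB_3rB_1y,\\
rA_1xA_2xA_3t&=yB_3tB_2rB_1y,\\
xA_2xA_3t&=yB_3tB_2rB_1rA_1y,\\
xA_2yB_3xA_3t&=tB_2rB_1rA_1y.
\end{aligned}\tag{1}
$$
The last line is a mixed cylinder with faces $(321)$ and $(450)$. So (1) rearranges the blocks by the involution $i\mapsto 3-i$ modulo $6$, and applying it again restores the original faces. Exchanging the roles of the two faces gives a third arrangement. Thus the conjugacies
$$(012)\sim(543),\qquad(321)\sim(450),\qquad(105)\sim(234)\tag{2}$$
are interchangeable. A solution of one gives a solution of any other by changing only $r,x,y$, and $\|\sigma\|$ grows by a factor $O(n)$.

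Note that any two distinct blocks lie in different faces in some arrangement in (2).

## 4. Mixed conjugacies fall into few classes

Take a conjugacy and declare $m$ of its twice-occurring variables *active*, with at least one active token in each face. Cutting before every active token gives $2m$ *blocks*. Let $\lambda$ pair the blocks that begin with the same variable. Let $\rho$ pair the blocks that are followed by the same variable.

The blocks together with $\lambda$ and $\rho$ form a **frame** $\Lambda$. A **state** of $\Lambda$ is an arrangement of its blocks into two cyclic words such that, whenever $c$ is followed by $d$, the block $\rho c$ is followed by $\lambda d$. These two adjacencies form the *edge* of the variable that begins $d$.

In this section only active variables are displayed or used in hexagons. An active variable, or its edge, is *spare* if another active variable has the same type.

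To *freeze* a variable is to declare it inactive. This joins blocks along its edge $e$ and gives a frame $\Lambda/e$ that depends only on $\Lambda$ and $e$. The states of $\Lambda/e$ are the states of $\Lambda$ containing $e$. A *substate* is obtained by freezing some variables.

All three arrangements in (2) have
$$\rho=(01)(23)(45),\qquad\lambda=(12)(34)(50).$$
They are the only mixed states of this frame. Indeed, every mixed state with three variables has the shape $(rxx)(ryy)$, this shape has two symmetries, and the frame has six automorphisms.

A **move** chooses a hexagon and passes to another arrangement in (2). Moves are reversible and take mixed states of a frame to mixed states of the same frame. A move of a substate is also a move of the state. States joined by moves are *connected*.

**Proposition 3.** Every frame with $m$ active variables has a set of $m^{O(1)}$ mixed states such that each of its mixed states is within $O(m)$ moves of one of them.

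### Vertices, chords and squares

A *vertex* of a frame is an orbit of $\langle\lambda,\rho\rangle$. It is a cycle of blocks with alternating $\lambda$ and $\rho$ links. A vertex with two blocks is *trivial*.

In a one-vertex frame we number the blocks around the vertex, so that each has a parity. One-vertex frames of the same size are isomorphic, and their automorphisms act transitively on blocks.

Draw the vertex of a one-vertex substate as a circle: join the beginnings of $\lambda$-paired blocks and the ends of $\rho$-paired blocks. Each frozen variable gives a *chord* between its two tokens. The chord is *even* if its ends lie in blocks of equal parity, and *odd* otherwise.

**Lemma 4.** Activating one even chord, or two crossing odd chords, leaves one vertex. Activating $k$ pairwise noncrossing odd chords gives $k+1$ vertices.

*Proof.* Consecutive blocks point in opposite directions around the circle. Activation cuts the circle twice, joins the two new ends, and joins the two new beginnings. For an even chord this reverses an arc. For an odd chord it closes the two arcs into separate circles. A further odd chord rejoins these circles if it crosses the first chord, and otherwise splits one of them. ∎

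**Lemma 5.** Let $\{c,c'\}$ be a trivial vertex and $d$ a block outside it. Every mixed state is within $O(1)$ moves of one in which $c\to d$ belongs to a spare edge.

*Proof.* The blocks $c,c'$ begin with one variable and are followed by another of the same type. (The two variables differ, because a face of a mixed state has at least three blocks.) Deleting $c,c'$ therefore leaves a mixed state $g$. The original state is $g$ with $c,c'$ inserted into one edge, in one of two ways. We show that any two insertions into $g$ are within $O(1)$ moves.

Suppose first that $g$ has three variables. The mixed states in which $c$ follows block $i$ are connected, since freezing that edge leaves the frame of (2). Call their class $a_i$. Similarly, let $b_j$ be the class in which $c$ precedes block $j$.

If $i$ is followed by $j$ somewhere in (2), then $a_i=b_j$. Inspection gives $a_i=b_{i+1}=b_{i-1}$ for all $i$, and also $a_2=b_0$. So all twelve classes coincide.

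In general, two edges of $g$ of different types lie in a hexagon, and we freeze the rest of $g$. Two edges of the same type are linked through a third edge. ∎

A state has a *square at* $c$ if $c$ is followed by $\lambda c$. Freezing that variable merges three consecutive blocks of a vertex and preserves the number of vertices. Each of the six blocks carries a square in some arrangement in (2).

**Lemma 6.** Suppose there is no trivial vertex, and let $c$ be a block. Every mixed state is within two moves of one with a square at $c$.

*Proof.* Let $c$ begin with $u$ and be followed by $v$. If $u=v$, we are done. If their types differ, then $c$ is a block of a hexagon containing both, and one move suffices.

Suppose they are distinct and of the same type. We find a hexagon, not containing $v$, for which the other tokens $\bar u,\bar v$ lie in different blocks.

Start with any hexagon containing $u$. If $\bar v$ lies in the block of $\bar u$, some other active variable $z$ occurs between them, because there is no trivial vertex. Exchange $z$ for the hexagon variable of its type. Now $z$ separates $\bar u$ from $\bar v$ in one direction around the face, and a retained hexagon variable separates them in the other.

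Move to an arrangement that puts $\bar u,\bar v$ in different faces. Then $c$ is still followed by $v$, and exactly one of $u,v$ is shared. So their types differ. ∎

Call a mixed state *twisted* if it has a one-vertex mixed substate with four variables. By Lemma 4, this means that some hexagon has an even chord.

A *mirror state* is one of the form
$$(xUxV)(yU^RyV^R),$$
where $U,V$ consist of shared variables and $R$ denotes reversal.

**Lemma 7.** An untwisted mixed state without trivial vertices has exactly two doubled variables. If it is not a mirror state, then for some hexagon there is a chord from block $0$ to block $5$ that is crossed by another chord.

*Proof.* For every hexagon $\{r,x,y\}$ all chords are odd. This has two consequences:

- any two variables doubled in the same face interlace;
- $x$ separates two shared variables in its face exactly when $y$ separates them in the other face.

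So the doubled variables of a face read $x_1\cdots x_kx_1\cdots x_k$, and they all separate the same pairs of shared variables. The shared variables therefore occupy at most two opposite gaps of this cyclic word. If $k\ge2$, another pair of opposite gaps is empty and gives a trivial vertex.

Hence the state is $(xUxV)(yU'yV')$, where $U',V'$ are permutations of $U,V$. If it is not a mirror state, the faces contain factors $rWs$ and $rW's$ made of shared variables. Choose them with $W$ shortest. Then $W$ and $W'$ have no common variable, and they are not both empty.

For the hexagon $\{r,x,y\}$, the chord of $s$ joins blocks $0$ and $5$. The chord of any variable in $WW'$ crosses it. ∎

### Small frames

Call a mixed state *flexible* if, for every block $c$, it is connected to a state with a spare square at $c$.

**Lemma 8.** Consider mixed states of a one-vertex frame with $m$ variables.

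**(a)** Let $m=4$. All states with a spare square at a block of parity $\epsilon$ lie in one connected class $[\epsilon]$. Every state lies in $[0]$ or $[1]$. If the $\lambda$ and $\rho$ links of a spare variable cut off an arc of three blocks, the state lies in the class given by the parity of the middle block.

**(b)** Let $m=5$. Every state is flexible, except possibly untwisted mirror states.

**(c)** Let $m=6$. A state obtained from a one-vertex mixed substate with four variables by activating two crossing odd chords is flexible.

*Proof.* **(a)** The states with a spare square at a given block are connected, since freezing it leaves the frame of (2). The state $(rxxzz)(ryy)$ has spare squares at two blocks at distance two. The symmetry of the frame gives the first claim.

A spare variable $z$ is an even chord of the hexagon formed by the other three variables. If its ends lie in one block, it is a square. Otherwise they lie in blocks $i-1$ and $i+1$. Moving to the arrangement with a square at $i$ gives the shape $(rzxxz)(ryy)$. Here $x$ is a spare square, and the links of $z$ cut off the three blocks centred at it. This proves the other claims.

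**(b)** Suppose the state is neither twisted nor a mirror state. Take the hexagon from Lemma 7 and move to $(321)(450)$. There are now at least three doubled variables, so the new state is twisted by Lemma 7. We may therefore assume that the state is twisted.

In its four-variable substate, at most two blocks contain the frozen variable. There are four blocks of each parity. So (a) gives a spare square at a block $d$ of the five-variable frame.

Freeze this square instead. The unaffected blocks keep their parities. Let $T(d,\epsilon)$ be the connected class of the states with a spare square at $d$ whose freezing lies in $[\epsilon]$. Our state belongs to one of these classes.

If $c,d$ are at distance at least two, there is a state with squares at both that stays mixed when both are frozen. To obtain it, join the blocks along both edges and take a state from (2). Consequently
$$T(d,\ c\bmod 2)=T(c,\ d\bmod 2).$$
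Given $d,d'$ of equal parity, there is a block $c$ of either parity at distance at least two from both. So $T(d,\epsilon)$ depends only on $\delta=d\bmod2$ and $\epsilon$. Call it $T_{\delta\epsilon}$. We have $T_{01}=T_{10}$.

It remains to show $T_{00}=T_{11}$. Number the blocks so that $\rho=(01)(23)\cdots(89)$ and $\lambda=(12)\cdots(90)$. Let $e$ be the edge $0\to5$, $1\to6$. The vertex of $\Lambda/e$ reads
$$05,\ 4,\ 3,\ 2,\ 16,\ 7,\ 8,\ 9.$$
By (a), its states with a spare square at $2$ are connected to those with a spare square at $7$.

Now activate $e$ and freeze the square. In the first case the links of $e$ cut off the blocks $321,\,4,\,5$. In the second they cut off $678,\,9,\,0$. By (a), the two classes are $T(2,0)$ and $T(7,1)$. Hence $T_{00}=T_{11}$, and every class has a spare square at every block.

**(c)** In the four-variable substate, the two odd chords meet at most two blocks of each parity. By (a) we obtain a spare square at a block $d$ of the six-variable frame. We first arrange that freezing this square leaves a flexible state.

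If it does not, then by (b) it leaves a mirror state. We may assume this is $(xuvxw)(yvuyw)$: if $U$ or $V$ is empty, one move using the middle shared variable gives this shape. By symmetry, assume the square lies in the face of $x$.

Activate the square and freeze $x$. The result is $(uvw)(yvuyw)$ with a square inserted in the first face. It has one vertex, since without the square the blocks form the cycle
$$uv,\ uy,\ wy,\ wu,\ vu,\ vw,\ yw,\ yv,$$
where each block is named by its first variable and the next one. It is mixed. It is not a mirror state, because exactly one of its doubled variables is a square.

By (b) we can move to a spare square at a block not containing $x$. Rename that block $d$. Activating $x$ and freezing this square leaves a twisted five-variable state, which is flexible.

So we may assume that freezing the square at $d$ leaves a flexible state. This gives a spare square at every block not adjacent to $d$. For a block $c$ adjacent to $d$, first make a second square at a block $d'$ at distance at least two from both $c$ and $d$. Freezing only the square at $d'$ leaves a twisted state, and (b) applies again. ∎

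### Proof of Proposition 3

We use induction on $m$. For $m\le6$ there are boundedly many states.

A frame has $O(m^5)$ mirror states. Indeed, there are $O(m)$ shapes. In each shape, following $\lambda$ and $\rho$ alternately moves along $U$ or $V$ until it reaches a link of $x$ or $y$. So there are at most four vertices, and at most $(2m)^4$ identifications of the shape with the frame.

For $m\ge7$ we find an edge $e$, depending only on the frame, with this property:

> Every mixed state is within $O(1)$ moves of a mirror state, or of a state in which $e$ is spare.

The required set then consists of the mirror states and the set obtained inductively for $\Lambda/e$. It has $O(m^6)$ members.

If there is a trivial vertex, Lemma 5 supplies $e$. Otherwise fix a block $c$ and let $e$ be the square at $c$. Create this square by Lemma 6. If it is not spare, its variable belongs to every mixed substate, so $c$ is a block of every mixed substate. It therefore suffices to find a flexible substate with five or six variables, which needs only $O(1)$ moves.

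If the state is untwisted and not a mirror state, take the hexagon and the two crossing odd chords from Lemma 7. They form a one-vertex substate that is not a mirror state. Apply Lemma 8(b).

If the state is twisted, take a one-vertex mixed substate with four variables. If all its chords were odd and noncrossing, the frame would have $m-3$ vertices. But it has at most $m/2$, and $m\ge7$. So there is an even chord or a crossing pair of odd chords. Apply Lemma 8(b) or 8(c). ∎

## 5. Cutting an equation into mixed cylinders

Call an equation *ready* if, up to exchanging rows, it reads $rA=CrD$ and some internal variable has exactly one token in $C$. A *run* is a maximal sequence of consecutive wins by one variable.

**Lemma 9.** A sequence of wins by internal variables, none applied to a ready equation, can be shortened to $O(n^2)$ wins with the same result.

*Proof.* A run of a shared variable rotates a prefix, and we discard its full turns. A run of a doubled variable shortens the opposite row at each step. So each run has $O(n)$ steps, and it remains to count runs. Each run after the first begins with a win over the previous winner.

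If both heads are distinct shared variables, the equation is ready. A shared variable that loses to a doubled one becomes doubled. A doubled variable that loses to a doubled one becomes shared; call this a *creation*.

Before the first creation, shared and doubled winners alternate, and each shared winner then becomes doubled. So there are $O(n)$ runs in this period.

After a creation with winner $y$, a shared variable occurs between the head $y$ and $\bar y$. This persists while $y$ wins. Suppose a shared variable $r$ becomes the opposite head. The prefix before $\bar r$ then either contains $y$ exactly once or contains that shared variable. In both cases the equation is ready.

Hence no further win involves a shared variable, and each later change of winner is another creation. There are $O(n)$ of these. ∎

**Lemma 10.** Let $\mathcal E$ be solvable, proper and of rank $R$. Either $\mathcal E$ is low, or polynomially many neutral steps turn its first equation into a nonempty set of mixed cylinders. The steps are applied only to the first equation and its pieces, and the resulting system $\mathcal S$ satisfies $\mathcal S\approx\mathcal E$.

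*Proof.* We carry a solution along, starting with a shortest one, and remove two-token equations at once. If the solution has an empty value or calls for an operation that lowers the weight, we perform that operation and stop. Then $\mathcal E$ is low. Assume this never happens.

Call a cylinder *good* if its faces have a common variable. A good cylinder stays good while steps are applied elsewhere.

**Phase I: make all pieces good cylinders.** Call an equation *settled* if it is a good cylinder or is not a piece of the first equation. We work in rounds. A round ends when the number of tokens in settled equations increases, so there are $O(n)$ rounds.

At the start of a round all unsettled equations are *open*. During the round we set aside some *pending* cylinders. Consider the graph whose nodes are the open equations and the faces of pending cylinders. Its edges are the variables with both tokens in nodes. We maintain the invariant that the two faces of each pending cylinder are connected in this graph.

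Choose an open equation $P$, and process it as follows until it disappears.

*If $P$ is not ready,* apply the dictated step. A win by an inert variable either ends the round or moves a token along an edge. The latter preserves connectivity, as does a resulting removal.

*If $P$ is ready,* write it as $rA=CrD$. If $D$ is empty, then $P$ is a good cylinder and the round ends. Otherwise cut where the value of $Cr$ ends. This point lies inside a variable $w$ of $A$, since a token boundary would lower the weight. We obtain
$$rA'w'=Cr,\qquad w''A''=D.$$
The first equation becomes pending, and the second is the new $P$.

If the other occurrence of $w$ is in a settled equation, the round ends. Otherwise $w'$ and $w''$ connect the face $A'w'$ to the new $P$. The variable occurring once in $C$ connects the face $C$ to one of them. So the invariant holds.

Cuts and inert wins shorten $P$, and Lemma 9 bounds the steps between them. After polynomially many steps, either the round has ended or no open equation remains. In the latter case, if no cylinder is pending, Phase I is complete.

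Otherwise none of the pending cylinders is good. Add a matching edge between the two faces of each. By the invariant, no matching edge is a bridge. Theorem B, applied to the underlying simple graph, gives another perfect matching and hence an alternating cycle.

Thus there are distinct cylinders with faces $z_iA_i$ and $z_{i+1}B_i$, for $i\in\mathbb Z/k$ and $k\ge2$. Choose words $s_i$, no longer than the faces, with
$$z_iA_is_i=s_iB_iz_{i+1}.$$
These equalities remain true if each $z_i$ is replaced by
$$(s_iB_i)(s_{i+1}B_{i+1})\cdots(s_{i-1}B_{i-1})\,z_i.$$
Make this replacement and choose new values for the variables $t$ of these cylinders. This multiplies $\|\sigma\|$ by at most a polynomial. Now, for some word $q$,
$$z_1=s_1B_1q,\qquad z_2=qA_1s_1.\tag{3}$$

Rotate the first cylinder to $tAz=z'Bt$, where $\{z,z'\}=\{z_1,z_2\}$. Let $z'$ win over $tA$, let $z$ win over $z'B$, and remove $z=t$. The net substitution is
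$$z\mapsto z'Bt,\qquad z'\mapsto tAz'.$$
By (3), the new system has a solution in which $z'$ and $t$ take the values $s_1$ and $q$ in some order. The alternating cycle now has one cylinder fewer. Repeating this leaves a good cylinder and ends the round.

**Phase II: eliminate cylinders that are not mixed.** A good cylinder that is not mixed has a row without doubled variables. Apply dictated steps to this equation until it disappears.

We count as in [17]. A shared win keeps all tokens in their rows. A doubled win moves a token out of the row without doubled variables. An inert win moves a token out of the equation. So that row never gains a token, and only $O(n)$ wins are not shared. Theorem A shortens the stretches between them to polynomial length.

The other cylinders stay good, so we can repeat until all remaining pieces are mixed. If no piece remains, the number of equations has fallen and $\mathcal E$ is low. ∎

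## 6. Exposing a mixed cylinder without cuts

To compare different stages of a derivation, we need to undo the cuts of Lemma 10 while keeping one mixed cylinder.

A *trim* of an equation with distinct variable heads $u,v$ substitutes $u\mapsto qu$ and $v\mapsto qv$, with $q$ fresh, and cancels the leading $q$.

**Lemma 11.** Let $\mathcal E$ be solvable, proper and of rank $R$. Either $\mathcal E$ is low, or internal wins in its first equation, followed by one trim, give a system $\mathcal E'\approx\mathcal E$ with first equation
$$rAtC=tBrD,\tag{4}$$
where each of $A$ and $B$ contains some variable twice.

### Strands and copies

Under a solution, each equation spells a word. Each *position* of that word has an upper and a lower *slot*, lying in tokens of the two rows.

For each twice-occurring variable, join the $i$th slots of its two tokens by an edge. Attach a dangling edge to every other slot. The positions now form disjoint paths and cycles, called *leaves*. A set $J$ of positions cuts the leaves it meets into *$J$-strands*.

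Consider a sequence of neutral steps in which each removal substitutes for a variable that also occurs elsewhere. This holds in Section 5. Take a solution of the final system without empty values, and lift it to the initial system. Then:

- **(F1)** The positions of the final system form a subset $J$ of the initial positions, and its edges are the $J$-strands.
- **(F2)** The deleted positions are partitioned into intervals, each a *copy* of a variable or constant token $v$ of the final system. A copy has the length of $v$, and its $i$th position lies on the $i$th strand of $v$. Starting from a fixed token of $v$, the strands all enter the copy through the same row.

Both facts follow by induction on the steps. A win of $x$ over $y$ deletes the positions of the head $y$. It joins the strands of $y$, through those positions, to the first strands of $x$. The deleted interval becomes a copy of $y$, and each copy of $x$ splits into a copy of $y$ followed by a copy of $x$. Right wins are symmetric. A removal acts likewise, with nothing left of $x$. A cut only splits copies.

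The number of copies of each symbol does not depend on the solution. After $s$ steps there are at most $2^s$ copies in total.

### Proof of Lemma 11

Apply Lemma 10. All positions of the resulting cylinders, and all copies, lie in the word spelled by the first equation of $\mathcal E$. They are therefore ordered from left to right.

**Preparing the cylinders.** For each cylinder $Q:t\alpha=\beta t$, let $K_Q$ consist of $t$ and a hexagon $\{r,x,y\}$.

Apply right wins of $t$ over all of $\alpha$. Now $Q$, and every copy of $t$, has a copy of $r$ to its right. Hence the rightmost copy of a variable in $K_Q$ lies to the right of $Q$ and is a copy of some $w\ne t$. The rightmost copy remains a copy of $w$ under wins by variables of $K_Q$, and under right wins by those other than $w$.

Rotate $Q$ to the form $rAt=tBr$. Suppose $w$ is doubled. Exchanging the names $r,t$ if necessary, we may assume that $w=y$ lies in the row beginning with $t$. Right wins of $t$ give the first line of (1). The wins in (1), followed by a rotation, give an equation $yA'\,t=tB'\,y$.

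After renaming, every cylinder is therefore mixed and has the form
$$rAt=tBr,$$
and the rightmost $K_Q$-copy is a copy of $r$ lying to the right of $Q$. Call that copy $J_Q$.

By Section 3, this system has a solution with $\log\|\cdot\|\le h(\mathcal E)+\mathrm{poly}$. If that solution has an empty value, $\mathcal E$ is low. Otherwise, in each cylinder replace the value of $r$ by that of $tBr$. This is again a solution, and now **every position of the cylinder has a slot in a token of $r$**.

Lift it to a solution $\sigma$ of $\mathcal E$. Then $\log\|\sigma\|\le h(\mathcal E)+\mathrm{poly}$, and the number $N$ of copies is at most $2^{\mathrm{poly}}$.

Choose the cylinder $Q$ for which $J_Q$ is leftmost. Let $J$ consist of all positions of the first equation from the start of $J_Q$ onward, together with all positions of the other equations.

**Claim 1.** A path in a leaf that avoids $J$ has at most $3N+2$ positions.

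Every position of a cylinder $Q'$ is an end of a strand of its variable $r$. That strand meets $J_{Q'}\subseteq J$. So a path avoiding $J$ contains at most two cylinder positions. Its remaining positions lie on at most three strands, each with at most $N$ positions.

**Claim 2.** Up to exchanging rows, the $J$-strands pair the slots of $J_Q$ in the way that the variables of $K_Q$ pair the slots of a solution of $rAt=tBr$.

Let $I$ be the interval of $Q$ under the final token $r$ of its lower row. Letting $r$ win over $tB$ would delete the rest of $Q$ and reproduce $rAt=tBr$ on $I$. By (F1), slots of $I$ paired by a variable of $K_Q$ in this equation are joined by paths. These paths use only positions of $Q$ and strands of variables in $K_Q$, so they can meet $J$ only in $J_Q$.

For each position $i\in I$, the strand leaving its lower slot crosses $J_Q$ at the corresponding position $i'$. These are the only strands that meet $J_Q$.

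Adjust the ends of each path as follows. If it ends at the lower slot of $i$, stop it at $i'$. If it ends at the upper slot of $i$, continue it through $i$ until it reaches $i'$. The result is a $J$-strand. By (F2), this correspondence preserves the order of positions, and either keeps both rows or exchanges them. This proves Claim 2.

**Returning to $\mathcal E$.** Apply the steps dictated by $\sigma$ to the first equation of $\mathcal E$, for as long as they are internal wins that delete no position of $J$. Call the result $\mathcal E''$.

Its strands avoid $J$. By Claim 1 and (F2), each of its symbols has at most $3N+2$ copies. So lifting any solution from $\mathcal E''$ costs a factor at most $2^{\mathrm{poly}}$, and $\mathcal E''\approx\mathcal E$.

If the next dictated step is a tie or an inert win, it lowers the rank, and $\mathcal E$ is low.

Otherwise both heads cover the first position of $J$. They are variables: this follows from their lengths if they start earlier, and from Claim 2 if they start there. Trim, giving $q$ the possibly empty value that precedes $J$. The resulting system $\mathcal E'\approx\mathcal E$ has position set $J$, and its edges are the $J$-strands.

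By Claim 2 there are slots $a_1<a_2<a_3<a_4$ in one row and $b_1<b_2<b_3<b_4$ in the other, with $a_1$ and $b_1$ at the first position, joined in the pairs
$$a_1b_4,\qquad a_2a_3,\qquad a_4b_1,\qquad b_2b_3.$$
The slots of one token are joined, in order, to the slots of a single other token. So these eight slots lie in eight different tokens. This gives the form (4). ∎

## 7. Absorbing the rest of the equation

A *fork* consists of a mixed conjugacy $\Gamma$ and an equation
$$k'C=kD,$$
where $\Gamma$ contains the factors $pk$ and $pk'$, and the variables $p,k,k'$ have no further occurrences.

**Lemma 12.** Replacing (4) by the fork
$$prA\sim ptB,\qquad tC=rD,$$
with $p$ fresh, preserves solvability and changes $h$ by $O(\log n)$.

*Proof.* Given a solution of (4), put $r^*=tBr$ and $t^*=rAt$. Then $t^*C=r^*D$, and
$$r^*A=tB\,rA\sim rA\,tB=t^*B.$$
Take $p$ empty.

Conversely, given a solution of the fork, choose a short $s$ with $prAs=sBpt$. Then $prAsC=sBptC=sBprD$. So the values $pr$ for $r$ and $s$ for $t$ solve (4). ∎

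Suppose a variable $z$ has one token in $\Gamma$ and the other in $C$ or $D$. By symmetry write $C=C_1zC_2$. An *absorption* makes the following three replacements in $\Gamma$:
$$pk\mapsto k'C_1pk,\qquad pk'\mapsto k',\qquad z\mapsto pz.$$
It replaces the equation by $zC_2=kD$.

The result is again a fork. If we ignore $p$, the variable $k$ has simply won over $k'C_1$.

**Lemma 13.** An absorption preserves solvability and changes $h$ by $O(\log n)$.

*Proof.* From a solution of the new fork, obtain one of the old fork by giving $k$ the value $k'C_1pk$, giving $z$ the value $pz$, and making $p$ empty.

For the converse, choose a hexagon of $\Gamma$ containing $p$. We claim that $\Gamma$ is interchangeable with an equation
$$zX=YkZ.\tag{5}$$
Here interchangeable means that solutions transfer both ways at a cost $O(n)$, changing only the hexagon variables and an auxiliary variable $t$.

If $z$ and $k$ lie in different blocks, use (2) to put them in different faces. Then write the conjugacy as $zA't=tB'k$.

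If they lie in the same block, then $k$ comes first, since it directly follows $p$. Choose the arrangement in which $p=r$ is shared, and name the faces so that $A_1=kA'zA''$. In (1), stop just after $y$ has won over $rkA'$. The equation then has the form (5). Solutions of the last line of (1) lift to it, and its solutions lift to the first line. This proves the claim.

Put $G=k'C_1$. Given a solution of (5) and of $GzC_2=kD$, define
$$z^*=YGz,\qquad k^*=GYk.$$
Both equations still hold:
$$z^*X=YGYkZ=Yk^*Z,\qquad Gz^*C_2=GYkD=k^*D.$$

Transferring back gives a solution of the old fork in which $k=k'C_1k_0$ for some word $k_0$. Hence $zC_2=k_0D$. To solve the new fork, give $k'$ the value $pk'$, give $k$ the value $k_0$, and make $p$ empty. ∎

After $O(n)$ absorptions the fork is *closed*: no variable of $CD$ occurs in $\Gamma$.

## 8. Proof of Proposition 2

Let $\mathcal E_0$ be solvable, proper and of rank $R$. Given $\mathcal E_i$, choose a shortest solution. If it has no empty value and dictates an internal win in the first equation, let $\mathcal E_{i+1}$ be the result. Then
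$$h(\mathcal E_i)-1\le h(\mathcal E_{i+1})<h(\mathcal E_i).\tag{6}$$
Otherwise stop. The sequence is finite. Its last member is low, since an erasure or the dictated step lowers its rank.

By Lemmas 11–13, each $\mathcal E_i$ is either low or satisfies $\mathcal E_i\approx\mathcal F_i$. Here $\mathcal F_i$ consists of a closed fork and the other equations of $\mathcal E_0$, which are unchanged. We show that these forks have only polynomially many possible equations and frames.

Throughout, tokens keep their identity when a win moves them. "Internal" and "inert" refer to the first equation of $\mathcal E_0$, and the trim variable $q$ also counts as internal.

**The equation of the fork.** Let it be $k'C=kD$. The words $C,D$ are proper suffixes of the rows of (4). An internal variable has either both or neither of its tokens in $CD$.

Now undo the trim and then the wins, one at a time. After a win of $x$, the head $x$ is outside $CD$. So $\bar x$ is outside $CD$, and so is the token just inserted before $\bar x$. The same holds for the tokens inserted by the trim. Hence $C,D$ are proper suffixes of the rows at every earlier stage, including $\mathcal E_0$.

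There are therefore $O(n^4)$ choices for $C$, $D$ and the head tokens $k,k'$.

**The frame of the fork.** Ignore $p$ for the moment. For a token $a$ that is not a head, let $\pi(a)$ be the preceding token, taken cyclically in a face. If $a$ is a head and the other head $b$ is internal, put $\pi(a)=\pi(\bar b)$.

The *pair* of an internal variable with token $a$ is $\{\pi(a),\pi(\bar a)\}$, when this is defined. Two internal heads have the same pair. The *profile* consists of the values of $\pi$ on inert tokens, together with the set of pairs.

The profile behaves as follows.

- A win by an internal variable $x$ changes $\pi$ only on the tokens of $x$. Before and after the win, the pair of $x$ is undefined or equals the pair of the other head. So the profile is unchanged.
- The trim gives $q$ the old pair of the heads. It adds one new pair, consisting of the two tokens of $q$.
- Passing from (4) to $rA\sim tB$, $tC=rD$ does not change $\pi$.
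- An absorption is a sequence of wins by the internal variable $k$.

All the forks therefore have the same profile.

Fix $C,D,k,k'$. This determines the tokens of $\Gamma$. Declare all variables occurring twice in $\Gamma$ active. Every other token of $\Gamma$ is either inert, with predecessor given by the profile, or is $\bar k$ or $\bar k'$, which follow $p$. So the blocks and $\lambda$ are determined.

The pairs of the profile that lie in $\Gamma$ are exactly the pairs of last tokens of $\rho$-paired blocks. (The variable $p$ takes over the common pair of $k$ and $k'$.) So $\rho$ is determined too.

**Conclusion.** Every $\mathcal F_i$ is specified by one of $O(n^4)$ choices of equation and frame, together with a mixed state of that frame. A move changes $h$ by $O(\log n)$. By Proposition 3, all the values $h(\mathcal F_i)$ lie in polynomially many intervals of polynomial length.

The same is then true of all values $h(\mathcal E_i)$ that exceed $M+\mathrm{poly}$. By (6), the sequence descends from $h(\mathcal E_0)$ to at most $M+\mathrm{poly}$ in steps of size at most $1$. Hence $h(\mathcal E_0)\le M+\mathrm{poly}$. ∎

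## 9. Short derivations

It remains to prove part 2 of Theorem 1. We use a doubling argument of the kind used for tracing curves on surfaces [5].

By part 1, the system has a solution whose equations spell words of total length $L\le2^{n^{O(1)}}$. Erase its empty variables, and then repeatedly apply the dictated step to the first equation. This ends in the empty system. At most $n$ of these steps reduce the size.

Consider a stretch of wins between two such steps. Let $N_x$ be one plus the number of copies of $x$ made during the stretch. Then $1\le N_x\le L+1$. When $y$ wins over $x$, the number $N_x$ increases by $N_y$.

Let $w_1,w_2,\ldots$ be the winners of successive runs, and let $a_i$ be the value of $N_{w_i}$ during run $i$. Run $i+1$ begins with a win over $w_i$. So either this win at least doubles $N_{w_i}$, or $a_{i+1}<a_i$.

The second alternative cannot hold $n$ times in a row, because a winner would repeat and no $N_x$ ever decreases. There are $O(n\log(L+1))$ doublings, and hence $O(n^2\log(L+1))$ runs.

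A run of a shared variable is a rotation, and we omit its full turns. Any other run shortens the opposite row at each step. So each run needs at most $n$ steps, and the whole derivation has polynomial length.

Such a derivation can be checked in polynomial time. It certifies solvability, because solutions lift along every step. Together with NP-hardness [16], this completes the proof of Theorem 1. ∎

## References

1. P. A. Abdulla, M. F. Atig, B. P. Diep, L. Holík, P. Janků. Chain-free string constraints. ATVA 2019; extended version arXiv:2307.03970.
2. J. D. Day, F. Manea. On the structure of solution sets to regular word equations. ICALP 2020, LIPIcs 168, 124:1–124:16. Theorem 8.11 in the journal version, *Theory of Computing Systems*.
3. J. D. Day, F. Manea, D. Nowotka. Upper bounds on the length of minimal solutions to certain quadratic word equations. MFCS 2019.
4. V. Diekert, S. Natterer, A. Thumm. Quadratic equations in graph products of groups and the exponent of periodicity. arXiv:2602.22123, 2026.
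5. J. Erickson, A. Nayyeri. Tracing compressed curves in triangulated surfaces. *Discrete & Computational Geometry* 49, 2013.
6. S. Gambhir. Satisfiability of word equations with length constraints is undecidable. arXiv:2612.13897, 2026.
7. A. Jeż. Word equations in non-deterministic linear space. *Journal of Computer and System Sciences* 123, 2022.
8. O. Kharlampovich, I. G. Lysënok, A. G. Myasnikov, N. W. M. Touikan. The solvability problem for quadratic equations over free groups is NP-complete. *Theory of Computing Systems* 47, 250–258, 2010.
9. M. Kontsevich, A. Zorich. Connected components of the moduli spaces of Abelian differentials with prescribed singularities. *Inventiones Mathematicae* 153, 2003.
10. A. Kotzig. On the theory of finite graphs with a linear factor II. *Matematicko-Fyzikálny Časopis* 9, 1959.
11. G. S. Makanin. The problem of solvability of equations in a free semigroup. *Matematicheskii Sbornik* 103(145), 147–236, 1977.
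12. Yu. Matiyasevich. A connection between systems of word and length equations and Hilbert's tenth problem. *Zapiski Nauchnykh Seminarov LOMI* 8, 1968.
13. W. Plandowski. Satisfiability of word equations with constants is in PSPACE. *Journal of the ACM* 51, 2004.
14. W. Plandowski, W. Rytter. Application of Lempel–Ziv encodings to the solution of word equations. ICALP 1998.
15. G. Rauzy. Échanges d'intervalles et transformations induites. *Acta Arithmetica* 34, 1979.
16. J. M. Robson, V. Diekert. On quadratic word equations. STACS 1999.
17. Y. Yonemoto. Quadratic word equations with a linear side: polynomial Nielsen graph diameter and NP-completeness. arXiv:2609.21785, 2026.
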